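\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.04in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cU}{{\mathcal U}}

\begin{document}

\title[Formality of singular complete intersections]
{The formality of complete intersections with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complex projective complete intersection is formal over $\bQ$, whatever its singularities. This was previously known for isolated singularities. The proof treats the cochains as an algebra over the polynomial ring generated by the hyperplane class. Combined with a singular Cartan model, the same method shows that a complete intersection of dimension $n\ge 2$ is formal over every field if $n$ is even or if the singularities are isolated. For every prime $p$ and every odd $n\ge3$ we exhibit an $n$-dimensional hypersurface which is not formal over $\bF_p$. Using intersection cohomology, we also treat varieties defined by one more equation than their codimension.
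\end{abstract}

\maketitle

\section{Introduction}

Sullivan's theory of minimal models \cite{Su} singles out the \emph{formal} spaces, whose rational homotopy type can be recovered from the cohomology ring. Deligne, Griffiths, Morgan and Sullivan \cite{DGMS} proved by Hodge theory that smooth complex projective varieties are formal. Soon afterwards, Neisendorfer \cite{Ne} determined the rational homotopy groups of smooth complete intersections.

Singular varieties behave differently. By results of Simpson \cite{Si} and Kapovich-Koll\'ar \cite{KK}, every finitely presented group is the fundamental group of a projective variety, and even of a surface with normal crossings. Hence formality fails already for \emph{local} complete intersections. In the positive direction, Chataur, Saralegi-Aranguren and Tanr\'e \cite{CST} treated nodal hypersurfaces in $\bP^4$. Chataur and Cirici \cite{CC} then proved the formality of several classes of projective varieties with isolated singularities, among them the complete intersections with isolated singularities; see \cite{Li} for a recent application. Their argument uses the weight spectral sequence of an isolated singularity and the connectivity of its link. To our knowledge it has remained open, even for hypersurfaces, whether the singularities have to be isolated.

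Less is known with coefficients of positive characteristic. For each prime $p$, Ekedahl \cite{Ek} found a smooth projective variety with a nontrivial Massey product modulo $p$. El Haouari \cite{EH} showed that a simply connected finite complex which is formal over $\bQ$ is formal over $\bF_p$ for all but finitely many $p$. Cirici and Horel \cite{CH} obtained formality in a range of degrees depending on $p$ for varieties with cohomology of pure Tate type.

\medskip

In this paper, we settle the formality problem for complete intersections with a singular locus of any dimension. We first fix our conventions. A \emph{variety} $X\subset\bP^N$ is a closed complex algebraic subset, possibly reducible, with its reduced structure and its classical topology. We write $n$ for its dimension and $h$ for the hyperplane class. We call $X$ a \emph{complete intersection} if it is the zero set of $N-n$ homogeneous polynomials, so that set-theoretic complete intersections are included. We assume $n\ge2$ throughout.\footnote{A connected projective curve is homotopy equivalent to a wedge of closed orientable surfaces and circles, so it is formal over $\bQ$.}

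Our first result (Theorem \ref{t:rat}) states that
\begin{center}
\emph{every complete intersection is formal over $\bQ$.}
\end{center}
In particular, the rational homotopy type of an irreducible hypersurface is determined by its Betti numbers and one bilinear form (Corollary \ref{c:hyp}). The proof needs no Hodge theory. By a classical criterion (see \cite{HS}), an $(n-1)$-connected complex of dimension $2n$ is formal. The Lefschetz theorem says that $X$ has this connectivity \emph{relative to} $\bP^\infty$. We show that the criterion holds in the relative situation, because submodules of free $\bQ[h]$-modules are free.

The number of equations matters: Example \ref{e:surf} is a non-formal surface in $\bP^4$ defined by three equations. However, we prove in Theorem \ref{t:one} that \emph{an irreducible variety of dimension $n\ge5$ which is defined by $N-n+1$ equations and has $H^{2n-1}(X;\bQ)=0$ is formal over $\bQ$}. Here an obstruction appears in the top degree, and we remove it by means of the Hodge-Riemann relations for intersection cohomology.

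\medskip

We then turn to an arbitrary coefficient field $k$. By Theorem \ref{t:field} and Corollary \ref{c:field}, \emph{a complete intersection $X$ is formal over $k$ in each of the following cases:
\begin{itemize}
\item $n$ is even;
\item $X$ is smooth or has only isolated singularities;
\item the degree of some irreducible component of $X$ is invertible in $k$.
\end{itemize}}
\noindent In positive characteristic this appears to be new even for smooth $X$. Some condition is needed in odd dimensions. For every prime $p$ and every odd $n\ge3$, Example \ref{e:modp} gives a union of two smooth hypersurfaces of degree $p$ in $\bP^{n+1}$ which carries a nontrivial triple Massey product modulo $p$.

\section{Preliminaries}\label{s:prel}

In \S\ref{ss:form} we recall the notion of formality and the Lefschetz theorem. In \S\ref{ss:mod} we collect the facts on algebras over a polynomial ring which are used in all our proofs.

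\subsection{Formality. The Lefschetz theorem}\label{ss:form}
Let $k$ be a field. Differential graded (dg) algebras are associative, unital and non-negatively graded, with differential of degree $+1$. A dg algebra is \emph{formal} if a chain of quasi-isomorphisms of dg algebras connects it to its cohomology, taken with the zero differential.

A space $X$ is \emph{formal over $k$} if its singular cochain algebra $C^*(X;k)$ is formal. Over $\bQ$ we shall prove formality in Sullivan's sense: the algebra $A_{PL}(X)$ of polynomial forms is connected to its cohomology through \emph{commutative} dg algebras. This implies that $C^*(X;\bQ)$ is formal, see \cite[\S10]{FHT}. In a formal dg algebra, every triple Massey product contains zero.

We set $R=k[h]$, with $h$ of degree $2$. The cohomology of a projective variety is a graded $R$-algebra. The following form of the Lefschetz theorem is well known.

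\begin{proposition}\label{p:lef}
Let $X\subset\bP^N$ be the zero set of $N-r$ homogeneous polynomials. Then $R^i\to H^i(X;k)$ is bijective for $i<r$ and injective for $i=r$.
\end{proposition}

\begin{proof}
The complement $\cU=\bP^N\setminus X$ is a union of $N-r$ affine open sets. The affine vanishing theorem and the Mayer-Vietoris spectral sequence give $H^i(\cU;k)=0$ for $i\geq 2N-r$. By Poincar\'e duality, $H^i(\bP^N,X;k)=H^i_c(\cU;k)=0$ for $i\le r$.
\end{proof}

For $r\ge2$, the homotopy version of this theorem \cite{GM} shows that $X$ is simply connected.

\subsection{Models over $k[h]$}\label{ss:mod}
A \emph{dg $R$-algebra} is a dg algebra with a chosen central cocycle $h$ of degree $2$. Formality of such algebras in characteristic zero has been studied in the context of group actions, see \cite{Lil}. We write $T(V)$ and $\Lambda V$ for the free associative and the free graded commutative algebra on a graded vector space $V$.

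\begin{lemma}\label{l:model}
Let $r\ge2$, and let $A$ be a dg $R$-algebra such that $R^i\to H^i(A)$ is bijective for $i<r$ and injective for $i=r$. There is a quasi-isomorphism of dg $R$-algebras
\[
M=(R\otimes T(V),d)\longrightarrow A,\qquad V=\bigoplus_{m\ge r}V^m,\qquad V^m=W^m\oplus U^m,
\]
with the following properties, in which $M_{<m}=R\otimes T(V^{<m})$:
\begin{itemize}
\item[(i)] $dW^m=0$, and $W^m$ maps isomorphically onto a complement of the image of $H^m(M_{<m})$ in $H^m(A)$. This complement may be chosen arbitrarily.
\item[(ii)] $dU^m\subset M_{<m}$, and $d$ induces an isomorphism from $U^m$ onto the kernel of the map $H^{m+1}(M_{<m})\to H^{m+1}(A)$.
\end{itemize}
If $k=\bQ$ and $A$ is commutative, the same holds with $\Lambda V$ in place of $T(V)$.
\end{lemma}

\begin{proof}
Start with $M_{<r}=R$. Suppose that $M_{<m}\to A$ is bijective on $H^i$ for $i<m$ and injective on $H^m$. Adjoin generators of degree $m$ as in (i) and (ii). Send $W^m$ to representing cocycles, and send $u\in U^m$ to a primitive of the image of $du$.

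There are no elements of degree $1$, so in degrees $\le m+1$ we have $M_{<m+1}=M_{<m}\oplus V^m$. Hence this step adds $W^m$ to $H^m$, divides $H^{m+1}$ by the kernel in (ii), and leaves the lower cohomology unchanged. The induction continues, and $M$ is the union of the $M_{<m}$.
\end{proof}

For such a model $M$, we denote by $B\subset Z\subset M$ the coboundaries and the cocycles.

\begin{definition}
A \emph{projection} is an $R$-linear map $\psi:M\to H(M)$ of degree $0$ such that $\psi(z)=[z]$ for all $z\in Z$.
\end{definition}

A projection is a quasi-isomorphism of complexes. So $A$ is formal as soon as some projection is multiplicative.

\begin{lemma}\label{l:proj}
Let $M$ be as in Lemma \ref{l:model}.
\begin{itemize}
\item[(a)] Projections exist. If $\psi$ is a projection and $\lambda:B\to H(M)$ is $R$-linear of degree $-1$, then $\psi+\lambda\circ d$ is a projection.
\item[(b)] Assume $3r>2n$. Let $G$ be a graded $R$-algebra which vanishes in degrees $>2n$, and which is commutative in the case $M=R\otimes\Lambda V$. An $R$-linear map $\Phi:M\to G$ of degree $0$ with $\Phi(1)=1$ is multiplicative provided that
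\[
\Phi(uv)=\Phi(u)\Phi(v)\quad\text{for all } u,v\in V \text{ with } \deg u+\deg v\le 2n.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The graded $k[h]$-module $B$ is torsion-free and bounded below, hence it is free. Therefore $d:M\to B$ splits, and $Z$ is a direct summand of the graded $R$-module $M$. Compose a retraction $M\to Z$ with $Z\to H(M)$. The second assertion is clear.

(b) Compare $\Phi$ with the $R$-algebra homomorphism which agrees with it on $V$. The two maps coincide on words of length $\le2$. Longer words have degree $\ge 3r>2n$, so both maps vanish on them.
\end{proof}

\section{Rational formality via the hyperplane class}\label{s:rat}

In \S\ref{ss:ci} we prove that complete intersections are formal over $\bQ$. In \S\ref{ss:one} we allow one more equation.

\subsection{Complete intersections}\label{ss:ci}
We state the algebraic criterion over any field, since it is needed again in \S\ref{s:field}.

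\begin{proposition}\label{p:crit}
Let $n\ge2$, and let $A$ be a dg $R$-algebra with $H^i(A)=0$ for $i>2n$. Assume that $R^i\to H^i(A)$ is bijective for $i<n$ and injective for $i=n,n+1$. Then $A$ is formal. If $k=\bQ$ and $A$ is commutative, then $A$ is formal as a commutative dg algebra.
\end{proposition}

\begin{proof}
Take a model $M$ as in Lemma \ref{l:model} with $r=n$, and any projection $\psi$. Injectivity in degree $n+1$ means that $U^n=0$, so $V^n$ consists of cocycles. For $u,v\in V^n$ we get
\[
\psi(uv)=[uv]=[u][v]=\psi(u)\psi(v).
\]
By Lemma \ref{l:proj}(b), $\psi$ is multiplicative. Thus $A\leftarrow M\to H(M)$ is the required chain.
\end{proof}

\begin{theorem}\label{t:rat}
Let $X\subset\bP^N$ be a complete intersection with arbitrary singularities. Then $X$ is formal over $\bQ$, in Sullivan's sense.
\end{theorem}

\begin{proof}
A form representing the hyperplane class makes $A_{PL}(X)$ a commutative dg $\bQ[h]$-algebra. Its cohomology vanishes in degrees $>2n$. The map $R^i\to H^i(X;\bQ)$ is bijective for $i<n$ by Proposition \ref{p:lef}. It is injective for all $i\le 2n$, because $h^n\ne0$. Hence Proposition \ref{p:crit} applies.
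\end{proof}

Let now $X\subset\bP^{n+1}$ be an irreducible hypersurface with complement $\cU$. Put $P^i=H^i(X;\bQ)$ for $i$ odd, and $P^{2a}=\ker\big(h^{n-a}:H^{2a}(X;\bQ)\to H^{2n}(X;\bQ)\big)$ for $0\le a\le n$. Since $H^{2n}(X;\bQ)=\bQ h^n$, we have a decomposition of $R$-modules
\[
H^*(X;\bQ)=R/(h^{n+1})\oplus P .
\]
The exact sequence of the pair $(\bP^{n+1},X)$ gives isomorphisms compatible with $h$,
\begin{equation}\label{eq:P}
P^i\cong H^{i+1}_c(\cU;\bQ)\cong H_{2n+1-i}(\cU;\bQ),\qquad i\le 2n .
\end{equation}
We have $P^i=0$ for $i<n$. Moreover $hP=0$, because $h$ vanishes in $H^2(\cU;\bQ)$. So the only remaining product is $yy'=\beta(y,y')h^n$ for $y,y'\in P^n$, where $\beta$ is a bilinear form. Theorem \ref{t:rat} yields:

\begin{corollary}\label{c:hyp}
The rational homotopy type of an irreducible hypersurface $X\subset\bP^{n+1}$ is determined by its Betti numbers and the form $\beta$. If $\beta=0$, then $X$ is rationally homotopy equivalent to a wedge of $\bP^n$ and spheres. \qed
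\end{corollary}

\subsection{One more equation}\label{ss:one}
In this subsection the coefficients are rational, and we write $H^i=H^i(X;\bQ)$.

\begin{theorem}\label{t:one}
Let $X\subset\bP^N$ be an irreducible variety of dimension $n\ge5$ which is the zero set of $N-n+1$ homogeneous polynomials. If $H^{2n-1}(X;\bQ)=0$, then $X$ is formal over $\bQ$, in Sullivan's sense.
\end{theorem}

We first describe the low degrees of a model $M=R\otimes\Lambda V$ of $A_{PL}(X)$, given by Lemma \ref{l:model} with $r=n-1$. For $m=n-1,n$, set
\[
K^m=\ker(h:H^m\to H^{m+2}).
\]
Recall that $R^i\to H^i$ is injective for $i\le2n$. Hence $U^{n-1}=0$. For $m=n-1,n$ we may identify $H^m$ with the space of cocycles $R^m\oplus W^m$. Since $K^m\cap R^m=0$, we may choose $W^m\supset K^m$.

Since $n+2<2n-2$, products of two elements of $V$ do not occur in degrees $\le n+2$. For $m=n-1,n$, the cocycles of degree $m+2$ in $M_{<m+1}$ therefore form the space $h(R^m\oplus W^m)$, and there are no nonzero coboundaries among them. It follows that
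\[
U^{m+1}=\{a_x\mid x\in K^m\},\qquad da_x=hx\qquad(m=n-1,n),
\]
where $x\mapsto a_x$ is a linear isomorphism. For $x\in K^{n-1}$ and $y\in K^n$, we obtain a cocycle
\[
q(x,y)=a_x\,y+(-1)^n x\,a_y\in M^{2n}.
\]
Up to sign, it represents the Massey product $\langle x,h,y\rangle$.

\begin{lemma}\label{l:hodge}
The generators $a_x$, $x\in K^{n-1}$, can be chosen so that all the $q(x,y)$ are exact.
\end{lemma}

\begin{proof}
Let $\pi:\widetilde X\to X$ be a resolution, and let $\gamma:H^m\to IH^m(X)$ be the natural map to intersection cohomology. We use the following known facts.
\begin{itemize}
\item The maps $\pi^*$ and $\gamma$ have the same kernel on $H^m$, namely the classes of weight $<m$ (\cite[8.2.5]{De} and \cite{We}).
\item The map $\gamma$ is a morphism of mixed Hodge structures which commutes with $h$. It takes the cup product $H^n\times H^n\to H^{2n}\cong\bQ$ to the intersection pairing.
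\item The hard Lefschetz theorem and the Hodge-Riemann relations hold for the action of $h$ on $IH^*(X)$ (\cite{Sa}).
\end{itemize}
Let $x\in K^{n-1}$. Since $h$ is injective on $IH^{n-1}(X)$, we have $\gamma(x)=0$. Hence $x=d\xi$ in $A_{PL}(\widetilde X)$, where we denote elements of $M$ and their images by the same letters.

Suppose that $y\in K^n$ satisfies $\gamma(y)=0$, so that $y=d\eta$ in $A_{PL}(\widetilde X)$. In this algebra,
\[
q(x,y)=(a_x-h\xi)\,d\eta+(-1)^n d\xi\,(a_y-h\eta)+(-1)^n h\,d(\xi\eta).
\]
The forms $a_x-h\xi$ and $a_y-h\eta$ are closed, so all three terms are exact. Since $\pi^*$ is injective on $H^{2n}$, we get $[q(x,y)]=0$.

Thus $y\mapsto[q(x,y)]$ is a linear form on $\gamma(K^n)$. This space is a Hodge substructure of the primitive part of $IH^n(X)$, so the intersection pairing is nondegenerate on it. Hence there is $z_x\in K^n$ with $[q(x,y)]=[z_xy]$ for all $y\in K^n$, and we may choose $z_x$ linearly in $x$. Replace $a_x$ by $a_x-z_x$.
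\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
Choose the generators as in Lemma \ref{l:hodge}, and consider the following graded subspaces of $M$:
\begin{align*}
Q&=U^n\oplus U^{n+1}\oplus U^nU^n\oplus U^nW^n\oplus W^{n-1}U^{n+1},\\
E_1&=W^{n-1}\oplus W^n,\qquad E_2=W^{n-1}V^n .
\end{align*}
We shall construct a projection which vanishes on $Q$.

On $Q$ we have $d=h\partial$ for a linear map $\partial:Q\to E_1\oplus E_2$. It is injective on $U^n\oplus U^{n+1}$. In degree $2n$, it maps $U^nU^n$ injectively into $K^{n-1}U^n$, since the characteristic is zero. It maps the other two summands isomorphically onto $K^{n-1}W^n$ and $W^{n-1}K^n$. These two spaces intersect in $K^{n-1}K^n$. Hence $\ker\partial$ is spanned by the elements $q(x,y)$.

Let $\psi_0$ be any projection. By Lemma \ref{l:hodge} it vanishes on $\ker\partial$. So there is a linear map $t:E_1\oplus E_2\to H^*$ of degree $1$ with $t\circ\partial=-\psi_0$ on $Q$. Since $t(E_2)\subset H^{2n}=\bQ h^n$, we can write $t=h\,t'$ on $E_2$, with $t':E_2\to H^{2n-2}$. Extend $t$ and $t'$ by $R$-linearity.

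Let $p_i:M\to R\otimes E_i$ be the coordinate maps with respect to the monomials in the spaces $W^m$ and $U^m$. There are no nonzero coboundaries of degree $\le n$, so every element of $p_1(B)$ is divisible by $h$. We may therefore define an $R$-linear map of degree $-1$,
\[
\lambda:B\to H^*,\qquad \lambda(b)=t\big(p_1(b)/h\big)+t'\big(p_2(b)\big).
\]
On $Q$ we have $\lambda\circ d=t\circ\partial=-\psi_0$. Hence the projection $\psi=\psi_0+\lambda\circ d$ vanishes on $Q$.

It remains to check the condition of Lemma \ref{l:proj}(b), which applies since $3(n-1)>2n$. Let $u,v$ be generators with $\deg u+\deg v\le2n$. The condition holds if both are cocycles. Otherwise we may assume that $u$ lies in $U^n$ or $U^{n+1}$, so that $\psi(u)=0$. Then either $uv\in Q$, or $uv$ has degree $2n-1$, where the cohomology vanishes. In both cases $\psi(uv)=0$.
\end{proof}

\begin{remark}
The hypothesis $H^{2n-1}(X;\bQ)=0$ holds if the singular locus has codimension $\ge4$ in $X$. Indeed, this group is then isomorphic to $H_1(X_{\rm reg};\bQ)$. By the Lefschetz theorem for quasi-projective manifolds \cite{GM}, the latter is a quotient of $H_1$ of a general three-dimensional linear section of $X$, which vanishes by Proposition \ref{p:lef}.
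\end{remark}

\section{Formality over an arbitrary field via the Cartan model}\label{s:field}

A cocycle representing $h$ need not be central in $C^*(X;k)$. In \S\ref{ss:cartan} we replace $C^*(X;k)$ by a dg $R$-algebra. In \S\ref{ss:prim} we study the additional generator which appears when $n$ is odd and $h^{(n+1)/2}=0$. The formality theorem is proved in \S\ref{ss:end}.

\subsection{The singular Cartan model}\label{ss:cartan}
The following construction is the circle case of Franz's model \cite{Fr}. We include the short argument, since we need its details. We use normalized singular chains with coefficients in $k$, and the Koszul sign rule. The shuffle map $\nabla:C_*(Y)\otimes C_*(Y')\to C_*(Y\times Y')$ is associative and graded commutative, and it is a quasi-isomorphism of dg coalgebras \cite[\S17]{EM}.

Let $\theta\in C_1(S^1)$ be the loop $t\mapsto\exp(2\pi it)$. It is a cycle, and its coproduct is $\theta\otimes1+1\otimes\theta$. Its Pontryagin square is zero, since $\theta^2=-\theta^2$ over $\bZ$ by the commutativity of $S^1$. If $Y$ is an $S^1$-space, then $\theta$ acts on $C_*(Y)$ through $\nabla$. By these properties, the transposed operator $\iota$ is a derivation of $C^*(Y)$ of degree $-1$, with $\iota^2=0$ and $\delta\iota+\iota\delta=0$. Hence
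\[
A(Y)=\big(R\otimes C^*(Y),\ d=\delta+h\iota\big)
\]
is a dg $R$-algebra, natural in $Y$. It fits into an exact sequence
\begin{equation}\label{eq:gysin}
0\to A(Y)[-2]\stackrel{h}{\longrightarrow}A(Y)\longrightarrow C^*(Y)\to0 .
\end{equation}
By \eqref{eq:gysin} and induction on the degree, any quasi-isomorphism commuting with $\iota$ induces a quasi-isomorphism of the corresponding models.

\begin{lemma}\label{l:cartan}
Let $\pi:L\to X$ be a principal $S^1$-bundle over a connected space having the homotopy type of a finite complex. Then $\pi^*:C^*(X)\to A(L)$ is a quasi-isomorphism of dg algebras. The class of $h$ and the Euler class of $L$ span the same subspace of $H^2(X;k)$.
\end{lemma}

\begin{proof}
We have $\iota\circ\pi^*=0$, since $\theta$ acts by zero on the normalized chains of a trivial $S^1$-space. So $\pi^*$ is a map of dg algebras. It is a quasi-isomorphism if $X$ is a point, because $\iota:H^1(S^1)\to H^0(S^1)$ is bijective, and hence also if $X$ is contractible. In general we may assume that $X$ is a finite simplicial complex, and apply the Mayer-Vietoris argument to the cover by open stars. Finally, by \eqref{eq:gysin} and the Gysin sequence, both classes span the kernel of $H^2(X;k)\to H^2(L;k)$.
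\end{proof}

For a complete intersection $X\subset\bP^N$, we take for $L$ the restriction of the Hopf bundle. Then $A(L)$ is a dg $R$-algebra quasi-isomorphic to $C^*(X;k)$. In it, $h$ represents the hyperplane class up to a nonzero scalar, which plays no role below.

\subsection{A primitive of $h^j$}\label{ss:prim}
The algebra $A(L)$ is not commutative. The next lemma provides the amount of commutativity that we need.

\begin{lemma}\label{l:e}
Let $X$ be a complete intersection of dimension $n=2j-1$, and let $e\in A^n(L)$ satisfy $de=h^j$. Let $v\in A^n(L)$ be a cocycle. Then $ev+ve$ and $e^2$ are cocycles, and:
\begin{itemize}
\item[(a)] $[ev+ve]=0$;
\item[(b)] $[e^2]=0$ if the characteristic of $k$ is not $2$, or if $k=\bF_2$ and $j$ is even.
\end{itemize}
\end{lemma}

\begin{proof}
The two elements are closed because $h$ is central and $n$ is odd.

Let $S\subset\bC^j$ be the unit sphere with the scalar action. Put $L'=L\times S$ and $X'=L'/S^1$. Then $\rho:X'\to X$ is the sphere bundle of a sum $E$ of $j$ copies of a line bundle associated with $L$. The Euler class of $E$ is a multiple of $[h^j]=0$, so $\rho^*$ is injective in cohomology.

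By Lemma \ref{l:cartan}, $A(S)$ has the cohomology of $\bP^{j-1}$. Hence there is $e_0\in A^n(S)$ with $de_0=h^j$, and the cocycle $e_0^2$ is exact. We pull back $e$, $v$ and $e_0$ to $A(L')$, whose cohomology is $H^*(X';k)$. We claim that
\begin{equation}\label{eq:claim}
[e_0z+ze_0]=0\quad\text{for every cocycle } z\in A^n(L').
\end{equation}
If $z=dw$, then $e_0z+ze_0=d(we_0-e_0w)$. By Lemma \ref{l:cartan}, we may therefore assume that $z$ is the pullback of a cocycle $z'\in C^n(X')$. Let $S^1$ act trivially on $X'$. Using the equivariant map $L'\to X'\times S$, it suffices to prove the vanishing in $A(X'\times S)$. The transpose of $\nabla$,
\[
C^*(X'\times S)\longrightarrow\big(C_*(X')\otimes C_*(S)\big)^\vee,
\]
is a quasi-isomorphism of dg algebras. It commutes with $\iota$, where on the right $\theta$ acts on the second factor. It sends the pullbacks of $z'$ and $e_0$ to $z'\otimes1$ and $1\otimes e_0$, and these two odd elements anticommute. This proves \eqref{eq:claim}.

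Now $z_0=e-e_0$ is a cocycle of odd degree in $A(L')$. Let $\zeta$ be its class. By \eqref{eq:claim},
\[
\rho^*[ev+ve]=\zeta\,[v]+[v]\,\zeta,\qquad \rho^*[e^2]=\zeta^2 .
\]
The graded commutativity of $H^*(X';k)$ gives (a), and it gives (b) if the characteristic is not $2$.

Let $k=\bF_2$ and let $j$ be even. Since $n$ is odd, $\zeta^2=Sq^n\zeta=Sq^1Sq^{n-1}\zeta$. The connecting homomorphism of the pair formed by the disk bundle and the sphere bundle of $E$ commutes with Steenrod squares. It sends $\zeta$ to a multiple of the Thom class $\tau$, and
\[
Sq^{n-1}\tau=w_{2j-2}(E)\,\tau=j\,h^{j-1}\tau=0 .
\]
Hence $Sq^{n-1}\zeta=\rho^*b$ for some $b\in H^{2n-1}(X;\bF_2)$, and so $[e^2]=Sq^1b$. This class is zero because $H^{2n}(X;\bZ)$, the free abelian group on the irreducible components of $X$, has no torsion.
\end{proof}

\subsection{The formality theorem}\label{ss:end}
In this subsection we write $H=H^*(X;k)$.

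\begin{theorem}\label{t:field}
Let $X$ be a complete intersection of dimension $n\ge2$, and let $k$ be a field. Then $X$ is formal over $k$ in each of the following cases:
\begin{itemize}
\item[(a)] $n$ is even;
\item[(b)] $n=2j-1$, and $h^j\ne0$ in $H^{n+1}$;
\item[(c)] $n=2j-1$, and $h^{j-1}:H^{n+1}\to H^{2n}$ is surjective.
\end{itemize}
\end{theorem}

\begin{proof}
In cases (a) and (b), Propositions \ref{p:lef} and \ref{p:crit} show that $A(L)$ is formal. So we assume that (c) holds and that $h^j=0$ in $H$. Formality is preserved by field extensions, so we may also assume that $k$ is a prime field.

We have $H=R/(h^j)\oplus P$ as $R$-modules, where now $P=H^{\ge n}$. Let $M=R\otimes T(V)$ be a model of $A(L)$ as in Lemma \ref{l:model}, with $r=n$. Then
\[
V^n=W\oplus ke,\qquad dW=0,\qquad W\cong H^n,\qquad de=h^j .
\]
Put $\kappa=[e^2]\in H^{2n}$, where $e$ is normalized in Step 1.

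\smallskip
\noindent\emph{Step 1. Choice of a projection.}
Let $\psi_0$ be any projection. After subtracting an element of $W$ from $e$, we may assume that $\psi_0(e)=0$. By (c), there is a linear map $t:W\to H^{n+1}$ with $h^{j-1}t(v)=-\psi_0(ev)$. Extend it by $R$-linearity.

Let $p_W:M\to R\otimes W$ be the coordinate map. Since $B^n=0$, every element of $p_W(B)$ is divisible by $h$. Thus $\lambda(b)=t(p_W(b)/h)$ defines an $R$-linear map $B\to H$ of degree $-1$. It satisfies $\lambda(de)=0$ and $\lambda(d(ev))=\lambda(h^jv)=h^{j-1}t(v)$. Together with Lemma \ref{l:e}(a), this shows that the projection $\psi=\psi_0+\lambda\circ d$ satisfies
\begin{equation}\label{eq:psi}
\psi(e)=0,\qquad\psi(ev)=\psi(ve)=0\quad(v\in W),\qquad\psi(e^2)=\kappa .
\end{equation}

\smallskip
\noindent\emph{Step 2. A small model.}
Let $D$ be the quotient of the dg algebra $R\oplus Re$, with $de=h^j$ and $e^2=0$, by the elements of degree $>2n$. Its cohomology is $R/(h^j)$. Consider the dg $R$-module
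\[
G=D\oplus P,
\]
with the zero differential on $P$. We give it the $R$-bilinear product with unit $1\in D$ for which
\[
e\cdot e=\kappa,\qquad e\cdot P=P\cdot e=0,
\]
and which is the cup product on $P$. Triple products of elements of $Re\oplus P$ vanish for degree reasons, so this product is associative. The Leibniz rule holds because $h^jP=0$. Thus $G$ is a dg $R$-algebra.

There is a map of dg $R$-algebras $\sigma:M\to D$ with $\sigma(e)=e$ and $\sigma(W)=0$. Indeed, it extends over the remaining generators degree by degree, because $D$ has no cohomology in degrees $\ge n$. Let $\psi_P$ be the component of $\psi$ in $P$. Then
\[
\Phi=(\sigma,\psi_P):M\to G
\]
is an $R$-linear quasi-isomorphism with $\Phi(1)=1$. By \eqref{eq:psi}, it preserves products of two elements of $V^n$. By Lemma \ref{l:proj}(b), it is multiplicative. It remains to show that $G$ is formal.

If $\kappa=0$, the obvious map $G\to R/(h^j)\oplus P=H$ is a quasi-isomorphism of dg algebras. By Lemma \ref{l:e}(b), this finishes the proof unless $k=\bF_2$ and $j$ is odd.

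\smallskip
\noindent\emph{Step 3. The case $k=\bF_2$, $j$ odd.}
Here we no longer require $R$-linearity. It suffices to construct an $A_\infty$-quasi-isomorphism between the augmentation ideals of $H$ and $G$, since the bar and cobar constructions turn it into a chain of quasi-isomorphisms of dg algebras (see \cite{Ke}). In characteristic $2$, this means maps $f_m:(H^{>0})^{\otimes m}\to G^{>0}$ of degree $1-m$ such that $f_1$ is a quasi-isomorphism and
\begin{equation}\label{eq:ainf}
df_m(y_1,\dots,y_m)=\sum_{i=1}^{m-1}\Big(f_{m-1}(\dots,y_iy_{i+1},\dots)+f_i(y_1,\dots,y_i)f_{m-i}(y_{i+1},\dots,y_m)\Big).
\end{equation}

Write $x\in H^2$ for the class of $h$, to distinguish it from $h\in D$. Then $H^{>0}$ is the direct sum of the ideal $P$ and the span of $x,\dots,x^{j-1}$. By (c), we have $\kappa=x^{j-1}l$ for some $l\in H^{n+1}$. Let $\chi(a,b)\in\bF_2$ be $1$ if $a+b\ge j$, and $0$ otherwise. For $1\le a,b,c\le j-1$, set
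\begin{gather*}
f_1(x^a)=h^a,\qquad f_2(x^a,x^b)=\chi(a,b)\,h^{a+b-j}e,\\
f_3(x^a,x^b,x^c)=a\,\chi(b,c)\,x^{a+b+c-j-1}l\in P .
\end{gather*}
Let $f_1$ be the identity on $P$, let $f_2$ and $f_3$ vanish if one argument lies in $P$, and let $f_m=0$ for $m\ge4$. Clearly $f_1$ is a quasi-isomorphism, and \eqref{eq:ainf} holds for $m\le2$.

The values of $f_2$ annihilate $P$ by the definition of $G$. The values of $f_3$ lie in $P$ and have degree $>n$, so they also annihilate $P$. Hence all terms of \eqref{eq:ainf} vanish if $m\ge5$, or if $m\ge3$ and some $y_i$ lies in $P$. Two cases are left.

For $m=3$ and the arguments $(x^a,x^b,x^c)$, the left side is zero. The summands for $i=1$ and $i=2$ consist of four terms. We have
\[
f_2(x^ax^b,x^c)+f_2(x^a,x^b)f_1(x^c)=\chi(a+b,c)\,h^{a+b+c-j}e .
\]
The other two terms have the same sum, since $\chi(a,b+c)=\chi(a+b,c)$. So the right side is zero.

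For $m=4$ and the arguments $(x^a,x^b,x^c,x^g)$, put $s=a+b+c+g$. Every term on the right is a multiple of $x^{s-j-1}l$, with the following coefficients:
\begin{align*}
f_1(x^a)f_3(x^b,x^c,x^g)&:\quad b\,\chi(c,g),\\
f_3(x^ax^b,x^c,x^g)&:\quad (a+b)\big(1+\chi(a,b)\big)\chi(c,g),\\
f_3(x^a,x^bx^c,x^g)+f_3(x^a,x^b,x^c)f_1(x^g)&:\quad a\,\chi(b+c,g),\\
f_3(x^a,x^b,x^cx^g)&:\quad a\,\chi(b,c+g)+a\,\chi(c,g),\\
f_2(x^a,x^b)f_2(x^c,x^g)&:\quad \chi(a,b)\chi(c,g).
\end{align*}
Their sum is $(a+b+1)\chi(a,b)\chi(c,g)$. Suppose that $\chi(a,b)\chi(c,g)=1$, so that $s\ge2j$. If $s>2j$, then $x^{s-j-1}=0$. If $s=2j$, then $a+b=j$ is odd, and the coefficient vanishes. This proves \eqref{eq:ainf}, and the theorem.
\end{proof}

\begin{corollary}\label{c:field}
Let $X$ be a complete intersection of dimension $n\ge2$, and let $k$ be a field of characteristic $p>0$. Then $X$ is formal over $k$ if one of the following holds:
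\begin{itemize}
\item[(i)] $X$ is smooth or has only isolated singularities;
\item[(ii)] some irreducible component of $X$ has degree prime to $p$;
\item[(iii)] $X$ is irreducible, and its degree is not divisible by $p^2$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem \ref{t:field}(a), we may assume that $n=2j-1\ge3$.

(i) A general hyperplane section $Y$ of $X$ lies in the smooth locus and is a smooth complete intersection of dimension $n-1$. By Proposition \ref{p:lef}, $Y$ is connected, so $X$ is irreducible. By the same proposition, $h^{j-1}\ne0$ in $H^{n-1}(Y;k)$. Poincar\'e duality gives $\xi\in H^{n-1}(Y;k)$ with $h^{j-1}\xi\ne0$. The Gysin map $H^i(Y;k)\to H^{i+2}(X;k)$ commutes with $h$ and is bijective in the top degree. Hence condition (c) holds.

(ii) Here $h^n\ne0$, so condition (b) holds.

(iii) If (b) fails, then $h^j=p\,l$ for an integral class $l$. The class $h^{j-1}l$ has degree $(\deg X)/p$, which is prime to $p$. Hence condition (c) holds.
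\end{proof}

\begin{remark}
In all the above cases, a theorem of Jones \cite{Jo} shows that the cohomology of the free loop space of $X$ with coefficients in $k$ is the Hochschild homology of the graded algebra $H^*(X;k)$.
\end{remark}

\section{Examples}\label{s:ex}

We first compute a rational homotopy type by means of Theorem \ref{t:rat}. We then give two non-formal varieties, which show the limits of our results.

\begin{example}
Let $X$ be the hypersurface $\det=0$ in the projective space of $m\times m$ matrices, with $m\ge3$. It has dimension $n=m^2-2$, and its singular locus has dimension $n-3$. The complement is $PGL_m(\bC)$. Its rational cohomology is an exterior algebra on classes of degree $2i-1$ and weight $2i$, for $2\le i\le m$.

By \eqref{eq:P}, the space $P^n$ is one-dimensional, of weight $m^2-m<n$. Since $H^{2n}(X;\bQ)$ has weight $2n$, the form $\beta$ vanishes. Corollary \ref{c:hyp} gives a rational homotopy equivalence
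\[
X\simeq_\bQ\ \bP^n\vee\bigvee_{\emptyset\ne I\subset\{2,\dots,m\}}S^{\,2n+1-\sum_{i\in I}(2i-1)} .
\]
For $m=3$ this reads $X\simeq_\bQ\bP^7\vee S^7\vee S^{10}\vee S^{12}$. The cohomology of $X$ is not pure and its singularities are not isolated, so the criteria of \cite{CC} for these two situations do not apply.
\end{example}

The non-formal examples rest on the following computation. Let $X=X_1\cup X_2$ be a union of two distinct irreducible varieties of dimension $n$, and let $Y=X_1\cap X_2$. Restriction identifies $H^{2n}(X;k)$ with $H^{2n}(X_1;k)\oplus H^{2n}(X_2;k)=k^2$.

\begin{lemma}\label{l:massey}
Let $m$ be even. Let $l\in H^m(X_1;k)$ satisfy $l|_Y\in h\,H^{m-2}(Y;k)$, and let $y\in H^{2n-m}(X;k)$ satisfy $yh=0$. If $X$ is formal over $k$, then $(y|_{X_1}\cdot l,\,0)\in y\cdot H^m(X;k)$.
\end{lemma}

\begin{proof}
We use simplicial cochains for a triangulation in which $X_1$ and $X_2$ are subcomplexes, and we represent $y$, $h$ and $l$ by cocycles. Choose a cochain $e$ on $X$ with $\delta e=yh$. After changing $l$ by a coboundary, we find a cochain $\xi$ on $X_1$ such that $\xi|_Y$ is a cocycle and $l|_Y=h\xi|_Y$.

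The cochains $v=\delta\xi$ and $w=h\xi-l$ vanish on $Y$. Extend them by zero to $X$. Then $\delta v=0$ and $\delta w=hv$, so $ev-yw$ represents the Massey product $\langle y,h,[v]\rangle$. This cocycle is zero on $X_2$, and it equals $yl-\delta(e\xi)$ on $X_1$. Its class is therefore $(y|_{X_1}\cdot l,0)$.

The indeterminacy is $y\cdot H^m(X;k)+H^{2n-m+1}(X;k)\cdot[v]$. The second summand is zero, since $[v]$ restricts to zero on both components.
\end{proof}

\begin{example}\label{e:modp}
Let $p$ be a prime and let $n=2j-1\ge3$. Consider the hypersurface $X=X_1\cup X_2\subset\bP^{n+1}$, where
\[
X_1=\{z_1^p+\dots+z_{n+1}^p=z_0^p\},\qquad X_2=\{z_1^p+\dots+z_{n+1}^p=2z_0^p\}.
\]
Both components are smooth, and $Y=X_1\cap X_2$ is their common smooth hyperplane section $z_0=0$. We show that \emph{$X$ is not formal over $\bF_p$}.

By the Lefschetz theorem and Poincar\'e duality, $H^{n+1}(X_i;\bZ)$ is generated by a class $l_i$ with $h^{j-1}l_i=1$, and $h^j=p\,l_i$. Likewise $H^n(Y;\bF_p)=0$, and $H^{n+1}(Y;\bF_p)$ is one-dimensional. Both $l_1$ and $l_2$ restrict to the generator whose product with $h^{j-2}$ is $1$. By the Mayer-Vietoris sequence, $H^{n+1}(X;\bF_p)$ is spanned by $(l_1,l_2)$, and $h^j=0$ in this group.

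As in the proof of Corollary \ref{c:field}(i), there is $\xi\in H^{n-1}(Y;\bF_p)$ with $h^{j-1}\xi=1$. Hence $l_1|_Y=h\xi$. We apply Lemma \ref{l:massey} with $m=n+1$, $l=l_1$ and $y=h^{j-1}$. The class $(h^{j-1}l_1,0)=(1,0)$ does not lie in $h^{j-1}H^{n+1}(X;\bF_p)=\bF_p\cdot(1,1)$, which proves the claim.

By Theorem \ref{t:field}(b), the hypersurface $X$ is formal over every field of characteristic different from $p$. The simplest case is a union of two smooth quadrics in $\bP^4$ which are tangent along a quadric surface.
\end{example}

\begin{example}\label{e:surf}
Let $\ell_1,\ell_2\subset\bP^4$ be disjoint lines. Their union is smooth and is cut out scheme-theoretically by quadrics. Let $F_1,G_1,F_2,G_2$ be general quadrics containing it. Then the surfaces $X_i=\{F_i=G_i=0\}$ are smooth del Pezzo surfaces of degree $4$. Their intersection $Y$ is the disjoint union of $\ell_1$, $\ell_2$ and a finite set. As in \cite{SV}, the union $X=X_1\cup X_2$ is the zero set of the three polynomials
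\[
F_1F_2,\qquad G_1G_2,\qquad F_1G_2+G_1F_2 .
\]

Since $H^1(Y;\bQ)=0$, the space $H^2(X;\bQ)$ consists of the pairs $(z_1,z_2)$, with $z_i\in H^2(X_i;\bQ)$, such that $z_1\cdot\ell_a=z_2\cdot\ell_a$ for $a=1,2$. The two lines have self-intersection $-1$ on both surfaces. Hence $y=(\ell_1-\ell_2,\ell_1-\ell_2)$ is a class on $X$. It satisfies $yh=0$ and $y\cdot H^2(X;\bQ)\subset\bQ\cdot(1,1)$.

Take $l=\ell_1\in H^2(X_1;\bQ)$. Since the lines are disjoint, $h:H^0(Y;\bQ)\to H^2(Y;\bQ)$ is surjective, so $l|_Y$ is divisible by $h$. But $(y|_{X_1}\cdot l,0)=(-1,0)$. By Lemma \ref{l:massey}, \emph{$X$ is not formal over $\bQ$}. So Theorem \ref{t:rat} does not extend to all varieties defined by $N-n+1$ equations.
\end{example}

\end{document}
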